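# Point–plane incidences beyond the Rudnev–de Zeeuw bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $m$ points and $n\ge m$ planes in three-space, such that no line contains $s$ of the points and lies in $t$ of the planes. The Rudnev–de Zeeuw theorem bounds the number of incidences by $O(m^{1/2}n+sn+tm)$. We prove a stronger bound over every field, with the optimal main term $(mn)^{3/4}$. In characteristic zero we also go below the exponent $3/2$ when $m=n=N$: for fixed $s,t$ there are $O(N^{25/17})$ incidences. This improves the bound of Brass–Knauer and Apfelbaum–Sharir even over $\mathbb R$. In characteristic zero it follows that the maximum is $o(N^{3/2})$ exactly when $\max(s,t)=o(N^{1/4})$. We also determine its order for fixed $s,t\ge3$ and $n\ge m^{7/4}$.

## 1. Introduction

Let $P$ be a set of $m\ge1$ points and $Q$ a set of $n\ge1$ planes in affine or projective three-space over a field $\mathbb F$. Let $I=I(P,Q)$ be the number of incidences. We write $p$ for the characteristic and read $1/p$ as $0$ in characteristic zero. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide absolute constants. For integers $s,t\ge2$ we consider the condition

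$$\text{no line contains $s$ points of $P$ and lies in $t$ planes of $Q$.}\tag{$*$}$$

Equivalently, the incidence graph contains no $K_{s,t}$ formed by $s$ points and $t$ planes.

### Previous results

Under $(*)$, de Zeeuw [15, Theorem 4.1] proved

$$I\lesssim m^{1/2}n+sn+tm\tag{1}$$

for $m\le n$, assuming $m\lesssim p^2$ in positive characteristic. This refines the theorem of Rudnev [14], who assumed that no line contains $s$ points. To my knowledge, (1) has remained the best bound over general fields in its range. The bounds of Milojević, Sudakov and Tomon [13] need no condition on $p$, but they do not go below $N^{3/2}$ for $m=n=N$. In the plane, Lewko [11] and Miao and Xie [12] recently proved the Szemerédi–Trotter bound in positive characteristic.

More is known over $\mathbb R$.

* Under $(*)$ with $s,t$ fixed, the best upper bound I know is $O((mn)^{3/4}+m+n)$. It is due to Brass and Knauer [4], with logarithms removed by Apfelbaum and Sharir [1]. For $m=n=N$ it is again $N^{3/2}$, while the lower bound in [4] has exponent $7/5$.
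* Elekes and Tóth [7] obtained the main term $(mn)^{3/4}$ for planes whose points are not concentrated on a line.
* If no three points are collinear, then $I\lesssim m^{3/5}n^{4/5}+m+n$ (Edelsbrunner, Guibas and Sharir [6]; see also [1]). If no $k$ points are collinear, then $I=O_\varepsilon(k^{2/5}m^{3/5}n^{4/5+\varepsilon}+kn+m)$ (Basit and Sheffer [3], in dual form).

De Zeeuw [15] notes that it is unknown whether the better real bounds for few collinear points hold over other fields.

### New results

Put
$$U=(mn)^{3/4},\qquad A=s^{2/5}m^{3/5}n^{4/5},\qquad B=t^{2/5}m^{4/5}n^{3/5}.$$

**Theorem 1.** *Over any field, if $m\le n$ and $(*)$ holds, then*
$$I\lesssim (mn)^{3/4}+t^{1/3}(mn)^{2/3}+sn+tm+\frac{mn}{p}.$$
*In particular, if $m\le n$ and no line contains $k$ points of $P$, then $I\lesssim (mn)^{3/4}+kn+mn/p$.*

Theorem 1 implies (1), because $t^{1/3}(mn)^{2/3}=(tm)^{1/3}(m^{1/2}n)^{2/3}$, and $mn/p\lesssim m^{1/2}n$ when $m\lesssim p^2$. It lowers the main term by the factor $(n/m)^{1/4}$ and needs no size restriction.

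Our principal result goes below $(mn)^{3/4}$.

**Theorem 2.** *Over any field of characteristic zero, $(*)$ implies*
$$I\lesssim A+B+(mn)^{12/17}\min\{t^2m,\ s^2n\}^{1/17}+sn+tm .$$
*In particular, if $m=n=N$ and $s,t$ are fixed, then $I=O(N^{25/17})=O(N^{3/2-1/34})$.*

Along the way we answer de Zeeuw's question in characteristic zero and remove the $\varepsilon$ from the bound in [3].

**Theorem 3.** *Over any field of characteristic zero, if no line contains $k$ points of $P$, then*
$$I\lesssim k^{2/5}m^{3/5}n^{4/5}+kn+m.$$

Let $\operatorname{ex}(m,n;s,t)$ be the maximum of $I$ over configurations of at most $m$ points and at most $n$ planes satisfying $(*)$.

**Corollary 4.** *Let $\mathbb F$ have characteristic zero, and let $3\le s\le m$ and $3\le t\le n$.*

1. *For fixed $s,t$ and $n\ge m^{7/4}$, we have $\operatorname{ex}(m,n;s,t)=\Theta(m^{3/5}n^{4/5}+n)$.*
2. *If $s\ge t$ and $s\ge N^{3/17}t^{5/17}$, then $\operatorname{ex}(N,N;s,t)\asymp\min\{s^{2/5}N^{7/5},N^{3/2}\}+sN$.*
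3. *As $N\to\infty$, we have $\operatorname{ex}(N,N;s,t)=o(N^{3/2})$ if and only if $\max(s,t)=o(N^{1/4})$.*
4. *Theorem 1 is sharp up to a constant whenever $m\le n$ and $\max(A,B)\ge U$.*

Two problems remain open for $m=n$ and fixed $s,t\ge3$. In characteristic zero the true exponent lies between $7/5$ and $25/17$. In positive characteristic we do not improve the exponent $3/2$.

### Methods

Theorem 1 combines the projection argument of Elekes and Tóth [7] with Lewko's theorem.

For Theorems 2 and 3 we replace real cell decompositions by linear algebra. We attach vectors to points so that coplanar sets have small rank, and then convert rank deficiency into nonnegative weights on pairs. The conversion is a variant of the radial isotropic position of Barthe [2] and Forster [8]. Dvir and Gopi [5] earlier combined Veronese embeddings with rank bounds to count rich lines.

For Theorem 2 we delete a small set of incidences along rich lines, after which any two planes share few points.

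## 2. Preliminaries

Both $I$ and $(*)$ depend only on the incidence graph, so we may enlarge the field and work in $\mathbb P^3$. In characteristic zero the coordinates generate a field that embeds in $\mathbb C$, so we may assume $\mathbb F=\mathbb C$. Projective duality exchanges $(m,s)$ with $(n,t)$.

We use two quoted results.

**Theorem L** (Lewko [11, Theorem 1]). *In a plane over any field, $M$ points and $N$ lines have at most $3(MN)^{2/3}+M+N+2MN/p$ incidences.*

The same bound holds for points and lines in $\mathbb P^2$ or $\mathbb P^3$. To see this, pass to an infinite field, project generically and choose an affine chart.

**Proposition K** (Kollár [10, Proposition 14]). *Let two surfaces in $\mathbb P^3(\mathbb C)$, of degrees $d$ and $e$, have no common component. Let $r(x)$ be the multiplicity at $x$ of their reduced intersection curve $\Gamma$. Then $\sum_{x\in\Gamma}(r(x)-1)\le\frac12de(d+e-2)$.*

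Note that $r(x)$ is at least the number of lines of $\Gamma$ through $x$.

**Lemma 5.** *Take a set of points and a set of lines in $\mathbb P^2$ or $\mathbb P^3$. Suppose one of the sets has $N$ members. Suppose the members of the other have positive integer weights, each at most $\omega$, with sum at most $W$. Then the weighted number of incidences is*
$$\lesssim \omega^{1/3}(NW)^{2/3}+W+\omega N+NW/p .$$

*Proof.* For each integer $1\le i\le\omega$, apply Theorem L to the $W_i$ members of weight at least $i$. Sum over $i$, using $\sum W_i\le W$ and $\sum W_i^{2/3}\le\omega^{1/3}W^{2/3}$. ∎

## 3. Arbitrary fields: proof of Theorem 1

We first need a form of Beck's theorem.

**Lemma 6.** *There is an absolute constant $C_1\ge4$ with the following property. If a set of $M\ge1$ points has at most $M/C_1$ points on any line, then at least $M^2/2$ ordered pairs of distinct points span a line containing at most $C_1(1+M/p)$ of the points.*

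*Proof.* For $k\ge4(1+M/p)$, Theorem L shows that $O(M^2/k^3+M/k)$ lines contain at least $k$ points. So the lines containing between $k$ and $2k$ points account for $O(M^2/k+Mk)$ ordered pairs.

Sum this over the values $k=2^iC_1(1+M/p)\le M/C_1$ with $i\ge0$. The total is $O(M^2/C_1)$. The hypothesis forces $M\ge C_1$, so there are at most $M^2/C_1$ diagonal pairs. Now take $C_1$ large. ∎

For $q\in Q$, let $\kappa(q)$ be the largest number of collinear points in $P\cap q$. Call $q$ *spread* if $|P\cap q|>C_1\kappa(q)$.

**Planes that are not spread.** These contribute at most $C_1\sum_q\kappa(q)$ incidences. The terms with $\kappa(q)<s$ sum to at most $sn$.

For every other $q$, choose a line in $q$ containing $\kappa(q)$ points. By $(*)$, each line is chosen fewer than $t$ times. Weight each line by the number of times it is chosen. Lemma 5 gives
$$\sum_q\kappa(q)\lesssim sn+t^{1/3}(mn)^{2/3}+tm+mn/p.\tag{2}$$

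**Spread planes.** Let $C_2$ be a sufficiently large absolute constant, and suppose $C_2(1+m/p)\le\rho\le m$. Let $Q_\rho$ be the set of spread planes with $\rho\le|P\cap q|<2\rho$. Put
$$J=I(P,Q_\rho),\qquad \omega=2C_1(1+\rho/p).$$

Count the triples $(x,y,q)$ such that $q\in Q_\rho$, the points $x,y\in P\cap q$ are distinct, and the line $xy$ contains at most $\omega$ points of $P$. By Lemma 6 there are at least $\rho J/2$ such triples.

For an upper bound, fix $x\in P$ and let $r_x$ be the number of planes of $Q_\rho$ through $x$. The lines and planes through $x$ are the points and lines of a projective plane. Give each line through $x$ that contains between $2$ and $\omega$ points of $P$ a weight equal to its number of points of $P\setminus\{x\}$. These weights sum to at most $m$. Apply Lemma 5, sum over $x$, and use Hölder's inequality with $\sum_xr_x=J$:
$$\rho J\lesssim\sum_{x\in P}\Big(\omega^{1/3}(mr_x)^{2/3}+m+\big(\omega+\tfrac mp\big)r_x\Big)\le\omega^{1/3}mJ^{2/3}+m^2+\big(\omega+\tfrac mp\big)J.$$

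Since $\omega+m/p\le3C_1\rho/C_2$, the last term can be absorbed on the left. Hence
$$J\lesssim\frac{\omega m^3}{\rho^3}+\frac{m^2}{\rho}\lesssim\frac{m^3}{\rho^3}+\frac{m^3}{p\rho^2}+\frac{m^2}{\rho}\lesssim\frac{m^3}{\rho^3}+\frac{m^2}{\rho},$$
where the last step uses $\rho\ge m/p$.

Put $\rho_0=m^{3/4}n^{-1/4}+C_2(1+m/p)$ and sum over $\rho=2^i\rho_0\le m$ with $i\ge0$. Planes with fewer than $\rho_0$ points contribute at most $\rho_0n$. So the spread planes contribute
$$\lesssim\rho_0n+\frac{m^3}{\rho_0^3}+\frac{m^2}{\rho_0}\lesssim(mn)^{3/4}+n+\frac{mn}p+m^{5/4}n^{1/4}.$$
The last term is at most $(mn)^{3/4}$ because $m\le n$. Together with (2), this proves the first bound of Theorem 1. The second is the case $s=k$, $t=2$. ∎

## 4. A substitute for cell decompositions

In this section and the next, $\mathbb F=\mathbb C$. For a finite family of vectors $(v_x)_{x\in X}$ and a subset $S\subseteq X$, write $\operatorname{rk}S=\dim\operatorname{span}\{v_x:x\in S\}$.

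### From ranks to weights

**Lemma 7.** *Let $\sigma>0$, and suppose that $|S|\le\sigma\operatorname{rk}S$ for every $S\subseteq X$. Then there are weights $w(x,y)\ge0$ such that the sums $w(S)=\sum_{x,y\in S,\ x\ne y}w(x,y)$ satisfy*
$$w(X)\le2\sigma|X|\qquad\text{and}\qquad w(S)\ge|S|-\operatorname{rk}S\quad\text{for all }S\subseteq X.$$

*Proof.* We may assume that $X$ is nonempty and that the vectors span $\mathbb C^D$. They are nonzero by hypothesis. For $z\in[0,\infty)^X$ put
$$M(z)=\sum_xe^{z_x}v_xv_x^*,\qquad\Phi(z)=\log\det M(z)-\frac1{2\sigma}\sum_xz_x .$$

Choose a basis $\mathcal B\subseteq X$ greedily, in decreasing order of $z_x$. Then
$$\sum_{x\in\mathcal B}z_x=\int_0^\infty\operatorname{rk}\{x:z_x>\theta\}\,d\theta\ \ge\ \frac1\sigma\sum_{x\in X}z_x .$$
By the Cauchy–Binet formula, $\det M(z)\ge c\exp(\sum_{x\in\mathcal B}z_x)$, where $c>0$ is the least value of $|\det|^2$ over bases in the family. Thus $\Phi(z)\ge\log c+\frac1{2\sigma}\sum z_x$, and so $\Phi$ attains a minimum on $[0,\infty)^X$.

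At a minimum $z$ all partial derivatives are nonnegative. With $M=M(z)$, this says
$$\tau_x:=e^{z_x}v_x^*M^{-1}v_x\ge\frac1{2\sigma}\qquad\text{for all }x\in X.$$
Let $u_x$ be the unit vector in the direction of $M^{-1/2}v_x$. Then $\sum_y\tau_yu_yu_y^*=\mathrm{Id}$, so $\sum_y|\langle u_x,u_y\rangle|^2\le2\sigma$ for every $x$. Setting $w(x,y)=|\langle u_x,u_y\rangle|^2$ gives the first inequality.

Let $G_S$ be the Gram matrix of $(u_x)_{x\in S}$. Then $w(S)$ is the sum of the squared eigenvalues of the Hermitian matrix $G_S-\mathrm{Id}$. This matrix has eigenvalue $-1$ with multiplicity $|S|-\operatorname{rk}S$, which gives the second inequality. ∎

### Vectors that have small rank on every plane

Fix a representative in $\mathbb C^4$ for each point of $\mathbb P^3$. For a finite set $Y\subset\mathbb P^3$, let $h_Y(j)$ be the dimension of the space of functions on $Y$ given by forms of degree $j$. Equivalently, $h_Y(j)$ is the rank of the evaluation functionals at the points of $Y$ on forms of degree $j$.

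We have $h_Y(j)\le\binom{j+3}3$, and $h_Y(j)=|Y|$ for large $j$. We need two more standard facts, in which $\pi$ is any plane:
$$h_{Y\cap\pi}(j+1)\le h_Y(j+1)-h_{Y\setminus\pi}(j),\tag{3}$$
$$h_Y(j+1)\le\Big(1+\frac3{j+1}\Big)h_Y(j).\tag{4}$$

For (3), restrict the functions of degree $j+1$ from $Y$ to $Y\cap\pi$. The kernel contains the multiples of the linear form defining $\pi$, and these form a space of dimension $h_{Y\setminus\pi}(j)$.

For (4), fix a monomial order. Let $\mathcal M_j\subset\mathbb Z_{\ge0}^4$ consist of the exponents of the degree $j$ monomials that are not leading monomials of forms vanishing on $Y$. Then $|\mathcal M_j|=h_Y(j)$. If $\alpha\in\mathcal M_{j+1}$ and $\alpha_i>0$, then $\alpha-e_i\in\mathcal M_j$. Therefore
$$(j+1)|\mathcal M_{j+1}|=\sum_{\alpha\in\mathcal M_{j+1}}\sum_{i=1}^4\alpha_i\le\sum_{\gamma\in\mathcal M_j}\sum_{i=1}^4(\gamma_i+1)=(j+4)|\mathcal M_j|.$$

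**Lemma 8.** *Let $X\subset\mathbb P^3$ be finite and let $\sigma\ge1$. There are vectors $(v_x)_{x\in X}$ such that $|S|\le\sigma\operatorname{rk}S$ for all $S\subseteq X$, and such that every plane $\pi$ satisfies*
$$\operatorname{rk}(X\cap\pi)\le8\Big(\frac{|X|}\sigma\Big)^{2/3}+\frac{|X\cap\pi|}\sigma+1 .$$

*Proof.* We remove subsets $Y_1,Y_2,\dots$ from $X$ in turn. Let $X_i$ be the set that remains before step $i$, and stop when $|X_i|\le\sigma$.

If $|X_i|>\sigma$, let $j=j_i\ge0$ be the largest integer for which some $Y\subseteq X_i$ has $|Y|>\sigma h_Y(j)$. It exists, since $j=0$ qualifies and large $j$ do not. Let $Y=Y_i$ maximize $|Y|/h_Y(j)$ among the nonempty subsets of $X_i$. Then $h_Y(j)<|Y|/\sigma$.

By the maximality of $j$,
$$|S|\le\sigma h_S(j+1)\quad\text{for all }S\subseteq X_i.\tag{5}$$
In particular, $|X_i|\le\sigma\binom{j+4}3\le4\sigma(j+1)^3$.

By the choice of $Y$, every plane $\pi$ satisfies $h_{Y\setminus\pi}(j)\ge h_Y(j)\,(1-|Y\cap\pi|/|Y|)$. Combining this with (3) and (4) gives
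$$h_{Y\cap\pi}(j+1)\le h_Y(j)\Big(\frac3{j+1}+\frac{|Y\cap\pi|}{|Y|}\Big)\le\frac{3\cdot4^{1/3}\,|Y|}{\sigma^{2/3}|X_i|^{1/3}}+\frac{|Y\cap\pi|}\sigma.\tag{6}$$

For $x\in Y_i$, let $v_x$ be evaluation at $x$ on forms of degree $j_i+1$, with different $i$ placed in different summands of a direct sum. At most $\sigma$ points are left over. Give all of them the same nonzero vector, in one further summand.

Rank is additive over the summands, so (5) gives $|S|\le\sigma\operatorname{rk}S$ for all $S$. For the bound on planes, sum (6) over $i$ and add $1$ for the last summand. Here we use
$$\sum_i\frac{|Y_i|}{|X_i|^{1/3}}\le\int_0^{|X|}\theta^{-1/3}\,d\theta=\tfrac32|X|^{2/3}$$
and $\frac92\cdot4^{1/3}<8$. ∎

### Planes with few common neighbours

**Proposition 9.** *Let $k\ge1$. Suppose the incidence graph has a subgraph $G$ with at least $I/2$ edges, in which any two distinct planes have at most $k$ common neighbours. Then*
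$$I\lesssim k^{2/5}m^{3/5}n^{4/5}+kn+m.$$

*Proof.* Regard $Q$ as a set of points in the dual space. Apply Lemma 8 and then Lemma 7 to it, with
$$\sigma=4+m^{3/5}k^{-3/5}n^{-1/5}.$$

For $x\in P$, let $Q_x$ be the set of all planes of $Q$ through $x$, and let $N_x\subseteq Q_x$ be the neighbourhood of $x$ in $G$. The set $Q_x$ is the intersection of $Q$ with a plane of the dual space. Therefore
$$|N_x|\le w(N_x)+\operatorname{rk}N_x\le w(N_x)+8(n/\sigma)^{2/3}+|Q_x|/\sigma+1.$$

Each pair of distinct planes lies in at most $k$ of the sets $N_x$, so $\sum_xw(N_x)\le k\,w(Q)\le2k\sigma n$. Summing over $x$ gives
$$I/2\le2k\sigma n+8m(n/\sigma)^{2/3}+I/\sigma+m.$$
Since $I/\sigma\le I/4$, the result follows on substituting the value of $\sigma$. ∎

**Theorem 3 follows** by taking $G$ to be the whole incidence graph. ∎

## 5. Proof of Theorem 2

Under $(*)$, two planes may share many points, so Proposition 9 does not apply directly. We first delete some incidences. Write $a_+=\max(a,0)$, and let $Z(f)$ denote the zero set of $f$.

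The next lemma uses the flat-point argument of Guth and Katz [9].

**Lemma 10.** *Let $f\in\mathbb C[x_1,x_2,x_3]$ be nonzero and squarefree, of degree at most $b$, with no linear factor. For every finite $X\subset Z(f)$,*
$$\sum_{\text{lines }\ell\subset Z(f)}(|X\cap\ell|-3b)_+\le3|X|+6b^3 .$$

*Proof.* We may assume that $f$ is nonconstant. Let $H_x$ be the Hessian quadratic form of $f$ at $x$. For $e\in\mathbb C^3$ put
$$g_e(x)=H_x(\nabla f(x)\times e).$$
This is a polynomial in $x$ of degree at most $3b$. If $\nabla f(x)\ne0$, the vectors $\nabla f(x)\times e$ fill out the two-dimensional space $T_x=\{v:\nabla f(x)\cdot v=0\}$.

Suppose $x$ lies on three lines of $Z(f)$. Then $g_e(x)=0$ for all $e$. This is clear if $\nabla f(x)=0$. Otherwise the three directions are pairwise nonproportional zeros of $H_x$ in $T_x$, so $H_x$ vanishes on $T_x$.

We claim that some $g=g_e$ is coprime to $f$. For each irreducible factor $f_1$ of $f$, the set of $e$ with $f_1\mid g_e$ is Zariski closed. So if the claim fails, one factor $f_1$ divides every $g_e$. Then $H_x$ vanishes on $T_x$ at every $x\in Z(f_1)$ with $\nabla f(x)\ne0$. Such points exist because $f$ is squarefree.

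Near one of them, after permuting coordinates, $Z(f_1)$ is a holomorphic graph $x_3=\phi(x_1,x_2)$. Differentiating $f(x_1,x_2,\phi)=0$ twice shows that all second derivatives of $\phi$ vanish. So $Z(f_1)$ is a plane, a contradiction. This proves the claim.

A line of $Z(f)$ not contained in $Z(g)$ has at most $3b$ points on $Z(g)$. Each point outside $Z(g)$ lies on at most two lines of $Z(f)$. So these lines contribute at most $2|X|$ to the sum.

By Proposition K, the lines contained in $Z(f)\cap Z(g)$ have at most $|X|+6b^3$ incidences with $X$. ∎

**Proposition 11.** *Assume $(*)$, and let $b$ be an integer with $1\le b\le2m^{1/3}$. One can delete*
$$O\Big(\frac{tm^2}{b^3}+(tb)^{1/3}(mn)^{2/3}+tm+bn\Big)$$
*edges from the incidence graph so that any two distinct planes have at most $s+6b$ common neighbours in the remaining graph.*

*Proof.* Choose an affine chart containing $P$, and put $\sigma=6m/b^3$.

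*Decomposing $P$.* Repeatedly remove from $P$ a subset $S$ with $|S|>\sigma h_S(b)$, for as long as one exists. Let $P_0$ be the union of the removed sets and let $P_*$ be the remainder. Then
$$|S|\le\sigma h_S(b)\quad\text{for all }S\subseteq P_*.\tag{7}$$

By subadditivity of rank, $h_{P_0}(b)\le m/\sigma=b^3/6<\binom{b+3}3$. So some nonzero polynomial of degree at most $b$ vanishes on $P_0$, and we may take it to be squarefree. Its zero set is $\pi_1\cup\dots\cup\pi_a\cup Z(f)$, where the $\pi_i$ are planes, $f$ is squarefree with no linear factor, and $a+\deg f\le b$.

Partition $P_0$ into sets $P_i\subset\pi_i$ for $1\le i\le a$ and a set $P_f\subset Z(f)$.

*Deleting edges.* Call a line *rich* if it contains at least $s$ points of $P$. By $(*)$, a rich line lies in fewer than $t$ planes of $Q$. On each rich line $\ell$ we mark the following points:

1. any $(|P_*\cap\ell|-b-1)_+$ points of $P_*\cap\ell$;
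2. if $\ell\subset Z(f)$, any $(|P_f\cap\ell|-3b)_+$ points of $P_f\cap\ell$;
3. for each $i$ with $\ell\subset\pi_i$, all points of $P_i\cap\ell$.

Delete the edge $(x,q)$ whenever $x$ is marked on some rich line contained in $q$.

The components of the zero set that do not contain $\ell$ meet it in at most $b$ points in total. So a rich line has at most $(b+1)+3b+b\le6b$ unmarked points of $P$.

Now take distinct $q,q'\in Q$. If the line $q\cap q'$ is not rich, they have fewer than $s$ common neighbours. If it is rich, their remaining common neighbours are unmarked on it, so there are at most $6b$ of them.

*Counting the deleted edges.* We treat the three types of marks in turn.

For type 1, apply Lemma 7 to the degree $b$ evaluation functionals at the points of $P_*$. This is permitted by (7). A collinear set has rank at most $b+1$, and two distinct points lie on only one line. So the number of marks of type 1 is at most
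$$\sum_\ell w(P_*\cap\ell)\le w(P_*)\le2\sigma m=12m^2/b^3.$$

For type 2, Lemma 10 bounds the number of marks by $3m+6b^3\lesssim m$. Each mark causes fewer than $t$ deletions, so types 1 and 2 together cause $O(tm^2/b^3+tm)$ deletions.

For type 3, consider a deleted edge $(x,q)$ with $x\in P_i$. Either $q=\pi_i$, which accounts for at most $|P_i|$ edges, or $q\cap\pi_i$ is a rich line through $x$. Weight each such line by the number of planes of $Q\setminus\{\pi_i\}$ containing it. The weights are less than $t$ and sum to at most $n$. By Lemma 5 and Hölder's inequality, the number of deletions of type 3 is
$$\lesssim\sum_{i=1}^a\Big(t^{1/3}(|P_i|n)^{2/3}+t|P_i|+n\Big)\le(tb)^{1/3}(mn)^{2/3}+tm+bn.\qquad∎$$

**Proof of Theorem 2.** By duality it suffices to prove $I\lesssim T$, where
$$T=A+B+(t^2m^{13}n^{12})^{1/17}+sn+tm.$$
Put $\beta=(tm^2/T)^{1/3}$ and $b=\lceil\beta\rceil$. Since $T\ge tm$, we have $1\le b\le2m^{1/3}$.

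Apply Proposition 11. Either it deletes at least $I/2$ edges, or Proposition 9 applies with $k=s+6b$. In both cases
$$I\lesssim A+sn+tm+\frac{tm^2}{b^3}+b^{2/5}m^{3/5}n^{4/5}+(tb)^{1/3}(mn)^{2/3}+bn.$$

Each of the first four terms is at most $T$. Since $b\le2\max(1,\beta)$, it suffices to bound the last three terms with $b$ replaced by $1$ and by $\beta$.

With $1$ in place of $b$, they are
$$m^{3/5}n^{4/5}\le T,\qquad t^{1/3}(mn)^{2/3}=B^{5/6}n^{1/6}\le T,\qquad n\le T.$$

With $\beta$ in place of $b$, they are
$$\begin{aligned}
\beta^{2/5}m^{3/5}n^{4/5}&=(t^2m^{13}n^{12})^{1/15}\,T^{-2/15}\le T,\\
(t\beta)^{1/3}(mn)^{2/3}&=B^{10/9}\,T^{-1/9}\le T,\\
\beta n&=B^{5/6}n^{1/2}\,T^{-1/3}\le T.
\end{aligned}$$
Hence $I\lesssim T$. ∎

## 6. Sharpness

Write $[h]=\{1,\dots,h\}$.

### Theorem 1 in positive characteristic

Let $X,Y$ be positive integers with $3XY\le p$. Take the points $[X]^2\times[3XY]$ and the planes $x_3=ax_1+bx_2+c$ with $a,b\in[Y]$ and $c\in[XY]$. Then
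$$m=3X^3Y,\qquad n=XY^3,\qquad I=X^3Y^3\asymp(mn)^{3/4}.$$
A line in one of these planes is not vertical, so it contains at most $X$ of the points. Thus $(*)$ holds with $s=X+1$ and $t=2$. Up to a constant, the condition $3XY\le p$ says that $(mn)^{3/4}\ge mn/p$. So the main term of Theorem 1 cannot be lowered.

The term $mn/p$ is also needed. The set of all points and all planes of $\mathbb P^3(\mathbb F_p)$ satisfies $(*)$ with $s=p+2$ and $t=2$. It has $I\asymp p^5$, while the other terms of Theorem 1 are $O(p^{9/2})$.

### Characteristic zero

The main construction below is a version of the lattice construction of Brass and Knauer [4] that keeps track of $t$.

**Proposition 12.** *In characteristic zero, for $3\le s\le m$ and $3\le t\le n$,*
$$\operatorname{ex}(m,n;s,t)\gtrsim\min\{U,\max(A,B)\}+(s+t)^{1/3}(mn)^{2/3}+sn+tm.$$

*Proof.* By duality it suffices to attain each of $tm$, $t^{1/3}(mn)^{2/3}$ and $\min(U,B)$ up to a constant. In each example any two points will lie in fewer than $t$ planes, so $(*)$ holds.

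For $tm$, take $m$ points on a line and $t-1$ planes through that line.

For $t^{1/3}(mn)^{2/3}$, take a standard extremal example for the Szemerédi–Trotter theorem. It has at most $m$ points and at most $\lfloor n/(t-1)\rfloor$ lines in one plane, with $\gtrsim(mn/t)^{2/3}$ incidences. Take $t-1$ other planes through each line.

For $\min(U,B)$, put $h=\lfloor m^{1/3}\rfloor$ and $\nu=n/(3h)$. If $\nu<4$, then $U\lesssim m$ and the first example suffices. Otherwise put
$$u=\min\big\{\lfloor(t-1)/2\rfloor,\ \lfloor(\nu/4)^{3/8}\rfloor\big\}\ge1,\qquad y=(\nu/u)^{3/5}\ge2u.$$
Choose a prime $\lambda\in[y/2,y]$, so that $u\le\lambda$. The set
$$S=\{(1:a:a^2+c):a\in\mathbb F_\lambda,\ c\in[u]\}\subset\mathbb P^2(\mathbb F_\lambda)$$
has $u\lambda$ points, with at most $2u$ on any line.

Fix a point of $S$. The integer vectors that reduce modulo $\lambda$ to a multiple of its coordinate vector form a lattice of index $\lambda^2$. By Minkowski's theorem this lattice contains a vector $\xi\ne0$ with $\|\xi\|_\infty\le\lambda^{2/3}<\lambda$. The reduction of $\xi$ is nonzero, so it represents the given point. Choose one such $\xi$ for each point of $S$. These vectors are pairwise nonproportional.

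Let $P=[h]^3$, and let $Q$ consist of all planes that meet $P$ and have one of the chosen vectors as normal. Each linear form $\xi\cdot x$ takes at most $3h\lambda^{2/3}$ values on $P$. Hence $|Q|\le3hu\lambda^{5/3}\le n$.

Take two distinct points of $P$, and let $v$ be a primitive integer vector along the line joining them. A plane of $Q$ through both points has $\xi\cdot v=0$. Reducing modulo $\lambda$ shows that there are at most $2u<t$ such planes. Finally,
$$I=h^3u\lambda\gtrsim m\,u^{2/5}\nu^{3/5}\gtrsim\min\{m\,t^{2/5}\nu^{3/5},\ m\,\nu^{3/4}\}\asymp\min(B,U).\qquad∎$$

**Proof of Corollary 4.** All the lower bounds come from Proposition 12.

1. If $n\ge m^{7/4}$, then $m^{13/17}n^{12/17}$ and $m^{4/5}n^{3/5}$ are both at most $m^{3/5}n^{4/5}$. So Theorem 2 gives the upper bound. The lower bound matches it because $m^{3/5}n^{4/5}=U^{4/5}n^{1/5}\le U+n$.

2. The hypotheses give $B\le A$ and $t^{2/17}N^{25/17}\le A$. So Theorem 2 gives $I\lesssim s^{2/5}N^{7/5}+sN$. Theorem 1 gives $I\lesssim N^{3/2}+sN$.

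3. Put $\eta=\max(s,t)/N^{1/4}$. For $\eta\le1$, Theorem 2 gives $I\lesssim\eta^{2/17}N^{3/2}$. Proposition 12 gives $\operatorname{ex}(N,N;s,t)\gtrsim\min(1,\eta^{2/5})N^{3/2}$.

4. In this range the lower bound of Proposition 12 contains every term of Theorem 1, since $mn/p=0$. ∎
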